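\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\F}{\mathscr F}
\newcommand{\C}{\mathscr C}
\newcommand{\X}{\mathscr X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Gr}{\mathscr G}
\newcommand{\Sh}{\mathcal O}
\newcommand{\Ret}{\mathcal R}
\newcommand{\bN}{\bar N}
\newcommand{\bn}{\bar n}
\newcommand{\eps}{\varepsilon}
\newcommand{\vf}{\varphi}
\DeclareMathOperator{\ii}{i}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Bad}{Bad}

\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\newtheorem*{cors}{Corollary}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
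\newtheorem{obs}[teo]{Remark}

\title{Rank rigidity and the orbital counting problem for Zariski-dense groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count orbit points of Zariski-dense discrete subgroups of a higher rank simple Lie group, with no hyperbolicity or transversality assumption. The polynomial factor of the lattice asymptotic characterizes lattices: every other group loses a factor $\sqrt t$ on average, which is optimal in rank two. In every rank, we prove that a group with a positively recurrent Bowen-Margulis measure is either a lattice, or its Weyl chamber flow fibers over a mixing flow of finite measure. In the second case Roblin's counting theorem holds.
\end{abstract}

\section{Introduction}

Let $G$ be the identity component of a real algebraic group whose Lie algebra is simple, of real rank $r\geq2$. Let $X=G/K$ be its symmetric space and $o=[K]$. Throughout, $\G$ is a Zariski-dense discrete subgroup of $G$. The \emph{orbital counting problem} asks for the behaviour of
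$$\mathcal N(t)=\#\{\g\in\G:d(o,\g o)\leq t\}$$
as $t\to\infty$. Let $h$ be the exponential growth rate of this function.

For a lattice one has $\mathcal N(t)\sim c\,t^{(r-1)/2}e^{ht}$, by Eskin-McMullen \cite{EM}. In contrast, $\mathcal N(t)\sim c\,e^{ht}$ for Schottky groups (Quint \cite{Q5}) and for hyperconvex representations (Sambarino \cite{S}). The second formula has since been extended to Borel Anosov groups (Edwards-Lee-Oh \cite{ELO}, Chow-Sarkar \cite{CS}) and to several classes of relatively Anosov groups (Kim-Oh-Pan \cite{KOP}, Edwards-Lee-Oh \cite{ELO2}).

These infinite covolume results concern transverse groups, whose limit flags are pairwise in general position. Transversality is what makes the Weyl chamber flow fiber over a flow of rank one, see \cite[Proposition 3.5]{S} and \cite{KOW,KO}. Little is known without it. The purpose of this article is to show that the rank one behaviour is forced by the fact that $\G$ is not a lattice. Our first result has no other hypothesis.

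\begin{teoA}[See Section \ref{s:count}]
If $\G$ is not a lattice, then
$$\frac1t\int_0^te^{-hs}\mathcal N(s)\,ds=O(t^{(r-2)/2}).$$
\end{teoA}

When $r=2$ the average is bounded, and hyperconvex representations show that this is optimal.

\begin{cors}
Let $G$ have rank two, for instance $G=\mathrm{SL}(3,\R)$. Then $\G$ is a lattice if and only if the Ces\`aro averages of $e^{-ht}\mathcal N(t)$ are unbounded. In particular, if $\mathcal N(t)\asymp t^be^{ht}$, then either $b\leq0$, or $b=1/2$ and $\G$ is a lattice.
\end{cors}

An exact asymptotic requires a recurrence hypothesis, already in rank one, where Roblin's theorem \cite{R} assumes that the Bowen-Margulis measure is finite. Let $a:G\to\fa^+$ be the Cartan projection, $\Pi$ the set of simple roots, $\ii$ the opposition involution, $\F=G/P=K/M$ the Furstenberg boundary and $\sigma:G\times\F\to\fa$ the Iwasawa cocycle. We write $e^v$ for $\exp v$. Following Quint \cite{Q2}, a probability measure $\nu$ on $\F$ is \emph{$\vf$-conformal}, for $\vf\in\fa^*$, if
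$$\nu(\g E)=\int_Ee^{-\vf(\sigma(\g,\xi))}d\nu(\xi)$$
for all $\g\in\G$ and all Borel sets $E$. A $\vf$-conformal measure $\nu$ and a $\vf\circ\ii$-conformal measure $\bar\nu$ determine a \emph{Bowen-Margulis measure} $m$ on $\Omega=\G\backslash G$, invariant under $M\exp\fa$.

Finiteness of $m$ is not the right hypothesis here, since Fr\k aczyk-Lee \cite{FL} proved that it only holds for lattices. We use instead a condition on mean return times.

\begin{defi}\label{d:pr}
The measure $m$ is \emph{positively recurrent} if there exist a Borel set $Y\subset\Omega$ of finite measure, which almost every $\exp\fa$-orbit meets in positive Lebesgue measure, and a measure preserving bijection $T$ of $Y$ of the form
$$Ty=ye^{\tau(y)},$$
where $\tau:Y\to\fa$ is integrable and $\alpha(\tau)\geq1$ for all $\alpha\in\Pi$.
\end{defi}

In rank one this amounts to finiteness of $m$, by Kac's lemma. In higher rank it covers both families above. For a lattice take $Y=\Omega$. For a hyperconvex representation take the product of the base flow of \cite[Proposition 3.5]{S} with a ball of $\ker\vf$, and let $T$ be the time $L$ map of the base, for $L$ large.

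The definition puts no upper bound on the size of the set of returns of an orbit to $Y$. A priori its dimension in $\fa$ could be anything from $1$ to $r$, and products give intermediate examples when $G$ is not simple. Our main theorem says that only the two extremes occur.

\begin{teoB}[Rank rigidity, see Sections \ref{s:rig} and \ref{s:flow}]
Suppose that $m$ is positively recurrent, and that $\vf$ is positive on the nonzero vectors of the limit cone of $\G$. If $\G$ is not a lattice, then there exist a mixing flow $\psi$ on a finite measure space $(\X,\bar m)$, a cocycle $\kappa_t:\X\to\fa$ with $\vf(\kappa_t)=t$, and an isomorphism
$$(\G\backslash G/M,m)\simeq(\X\times\ker\vf,\bar m\otimes\Leb),$$
under which $e^v$ acts by $(p,z)\mapsto(\psi_tp,\,z+v-\kappa_t(p))$, where $t=\vf(v)$.
\end{teoB}

The core of Theorem B is Proposition \ref{p:rig}. For simple groups it contains the theorem of Fr\k aczyk-Lee, which is itself a measurable version of the rigidity of convex cocompact groups, due to Kleiner-Leeb \cite{KL} and Quint \cite{Q4}.

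For $\g=ke^{a(\g)}l$ with $k,l\in K$, put $\g^+=kM$ and $\g^-=(\g^{-1})^+$. By Quint \cite{Q1}, $h>0$ and there is a unit vector $u_\G\in\fa^+$ such that the elements of $a(\G)$ outside any open cone containing $u_\G$ have growth rate smaller than $h$. The \emph{growth form} is $\Theta=h\langle u_\G,\cdot\rangle$. It is positive on $\fa^+-\{0\}$, because $G$ is simple.

\begin{teoC}[See Section \ref{s:count}]
Under the hypotheses of Theorem B, if $\G$ is not a lattice, then
$$|\bar m|\,e^{-t}\sum_{\g\in\G:\ \vf(a(\g))\leq t}\delta_{\g^+}\otimes\delta_{\g^-}\to\nu\otimes\bar\nu$$
weakly on $\F\times\F$, where $|\bar m|$ is the total mass. If moreover $\vf=\Theta$, then
$$e^{-ht}\mathcal N(t)=\frac1{|\bar m|^2}\int_\X e^{ht-h\|\kappa_{ht}\|}\,d\bar m+o(1).$$
\end{teoC}

The last integrand is at most $1$, so $\mathcal N(t)=O(e^{ht})$. If $(\kappa_{ht}-tu_\G)/\sqrt t$ converges in law, as it does for hyperconvex representations, then $\mathcal N(t)\sim ce^{ht}$ with $c>0$. Without positive recurrence we only prove Theorem A. We do not know whether $\mathcal N(t)=O(e^{ht})$ for every $\G$ that is not a lattice.

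The starting point of the proofs is the idea of Einsiedler-Katok \cite{EK}, applied to Bowen-Margulis measures in \cite{FL}, that recurrence along a wall produces a product structure. In those works the measure is finite, so every direction is recurrent. Here no one-parameter subgroup needs to be recurrent. Section \ref{s:ps} fixes notation. In Section \ref{s:wall} we prove a version of the product argument that needs no invariant measure. In Section \ref{s:rig} we produce returns along walls, by letting one orbit of $T$ cross the boundaries of the Weyl chambers based on another. Section \ref{s:flow} completes the proof of Theorem B, and the last section proves Theorems A and C.

\section{Conformal measures}\label{s:ps}

\subsubsection*{Notation}

Write $P=M\exp(\fa)N$. Let $\bN$ be the opposite unipotent group, let $w_0\in K$ represent the longest element of the Weyl group, and let $\varrho$ be the sum of the positive roots with multiplicities. Put $G_R=\{g:d(o,go)\leq R\}$ and $\bN_R=\{\bn\in\bN:d(o,\bn o)<R\}$, define $N_R$ likewise, and let $\Omega_R$ be the image of $G_R$ in $\Omega$. The ball of radius $t$ in $\fa$ is $B_t$, and $|\cdot|$ is Lebesgue measure. We use that $\|\sigma(g,\xi)\|\leq\|a(g)\|$, and that multiplying $g$ by an element of $G_R$ changes $a(g)$ by at most $R$.

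For $g\in G$ put $g^+=gP$, $g^-=gw_0P$, $b^+(g)=\sigma(g,P)$ and $b^-(g)=\sigma(g,w_0P)$. Asymptotic rays do not move apart, so
\begin{equation}\label{e:asym}
d(ge^vo,g'e^vo)\leq d(go,g'o)\quad\text{if }g^\pm=g'^\pm\text{ and }v\in\pm\fa^+.
\end{equation}
In particular $e^v\bN_Re^{-v}\subset\bN_R$ for $v\in\fa^+$.

The Gromov product on the set $\F^{(2)}$ of transverse pairs is defined by $\Gr(g^-,g^+)=b^+(g)+\ii b^-(g)$. Its sign is opposite to that of \cite{S}. We need the usual contraction estimates. Suppose that $\min_\Pi\alpha(a(\g))\to\infty$. If $(\eta,\g^+)$ and $(\g^-,\xi)$ stay in a compact subset of $\F^{(2)}$, then
\begin{equation}\label{e:contr}
d(\g\xi,\g^+)\to0,\quad d(\g^{-1}\eta,\g^-)\to0,\quad\sigma(\g,\xi)+\Gr(\g^-,\xi)-a(\g)\to0.
\end{equation}
If $\g=ce^vc'^{-1}$ with $c,c'$ bounded and $v\in\fa^+$, then $d(\g^+,c^+)\to0$ and $d(\g^-,c'^-)\to0$.

By Benoist \cite{B1}, $\F$ has a unique minimal closed $\G$-invariant subset $\Lambda$. It is Zariski dense and lies in the support of every conformal measure. If an open set $B$ meets $\Lambda$, then $\G B=\F$, and $B\cap\Lambda$ is Zariski dense because finitely many of its translates cover $\Lambda$. We say that $R'$ is \emph{admissible} for $R$ if $c\bN_{R'}P$ meets $\Lambda$ for every $c\in G_R$. By compactness, every large $R'$ is admissible.

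\begin{teo}[Quint \cite{Q3}]\label{t:gap}
If $\G$ is not a lattice, then $\sum_{\g\in\G}e^{-\varrho(a(\g))}<\infty$.
\end{teo}

Indeed, Quint shows that the growth indicator is then strictly smaller than $\varrho$ on $\fa^+-\{0\}$.

\subsubsection*{Shadows}

Let $\nu$ be $\vf$-conformal, and put $\Sh_R(\g)=\{kM:d(ke^{a(\g)}o,\g o)\leq R\}$. If $d(ke^vo,\g o)\leq R$ for some $v\in\fa^+$, then $\|a(\g)-v\|\leq R$ and $kM\in\Sh_{2R}(\g)$. For $\g=ke^{a(\g)}l$ one has
\begin{equation}\label{e:sh}
l^{-1}\bN_{R/2}P\subset\g^{-1}\Sh_R(\g),\quad\text{and}\quad\|\sigma(\g,\cdot)-a(\g)\|\leq R\text{ on }\g^{-1}\Sh_R(\g).
\end{equation}
The inclusion follows from (\ref{e:asym}). For the inequality, note that $\g^{-1}k'e^{a(\g)}\in G_R$ when $k'M\in\Sh_R(\g)$, and apply $b^+$.

Fix $R_0$ such that $R_0/2$ is admissible for $0$, and $\eps_0>0$ such that $\nu(k\bN_{R_0/2}P)\geq2\eps_0$ for all $k\in K$. Then (\ref{e:sh}) gives the following form of the shadow lemma of \cite{Q2}.

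\begin{lema}\label{l:sh}
Let $R\geq R_0$. For all $\g\in\G$ and all Borel sets $E$,
$$\nu(\Sh_R(\g)\cap\g E)\leq C_R\,\nu(E)\,e^{-\vf(a(\g))}.$$
If $\nu(E)\geq1-\eps_0$, the left hand side is at least $C_R^{-1}e^{-\vf(a(\g))}$.
\end{lema}

\subsubsection*{The Bowen-Margulis measure}

In the coordinates $(\eta,\xi,b)=(g^-,g^+,b^+(g))$ on $G/M$, consider
$$d\tilde m=e^{\vf(\Gr(\eta,\xi))}d\bar\nu(\eta)\,d\nu(\xi)\,db.$$
Its $M$-invariant lift to $G$ induces the Radon measure $m$ on $\Omega$. The conditional measures of $m$ along $\bN$-orbits are
$$d\nu_y(\bn)=e^{\vf(b^+(g\bn))}d\nu(g\bn P),\qquad y=\G g.$$
In particular, given a conull set, for almost every $y$ it contains $y\bn$ for $\nu_y$-almost every $\bn$. Right multiplication by $w_0$ exchanges the roles of $(\nu,\vf,\bN)$ and $(\bar\nu,\vf\circ\ii,N)$. We write $\bar\nu_y$ for the resulting measures on $N$.

\section{The walls of the Weyl chamber}\label{s:wall}

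\subsubsection*{Conditional measures on fibers}

Let $G$ act on probability measures on $\F$, by letting $g\star\lambda$ be the normalization of $g_*(e^{-\vf(\sigma(g,\cdot))}\lambda)$. This action is continuous, and $\G$ fixes $\nu$.

For $J\subset\Pi$, let $P_J=LU$ be the parabolic subgroup whose Levi factor $L$ is the centralizer of $\fa_J=\bigcap_{\alpha\in J}\ker\alpha$. Let $\bar U$ be the opposite unipotent radical, and $Z_J=P_J/P\subset\F$. The groups $U$ and $\exp\fa_J$ act trivially on measures carried by $Z_J$. Let $\lambda_J$ be the $(K\cap L)$-invariant probability on $Z_J$. Its translates by $K$ are the \emph{round} measures on the fibers of $\F\to G/P_J$.

\begin{obs}\label{o:round}
The measure $\lambda_J$ is fixed by $P_J$ when $\vf=\varrho$. In general, $p\in P_J$ thus fixes it if and only if $(\vf-\varrho)(\sigma(p,\cdot))$ is constant on $Z_J$. The differences $\sigma(p,z)-\sigma(p,z')$, for $z,z'\in Z_J$, lie in the span of the coroots $\alpha^\vee$, $\alpha\in J$. For $p=e^{\alpha^\vee}$ one of them equals $2\alpha^\vee$. So the following are equivalent: the elements $e^{\alpha^\vee}$, $\alpha\in J$, fix $\lambda_J$; one has $\vf(\alpha^\vee)=\varrho(\alpha^\vee)$ for all $\alpha\in J$; the group $P_J$ fixes $\lambda_J$. In that case $G$ permutes the round measures.
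\end{obs}

Let $\nu^J_\xi$ be the conditional measure of $\nu$ on the fiber of $\F\to G/P_J$ through $\xi$. For $\g\in\G$ one has $\nu^J_{\g\xi}=\g\star\nu^J_\xi$ almost everywhere. A \emph{Lusin set} is a compact subset of $\F$ on which all the maps $\xi\mapsto\nu^J_\xi$ are continuous.

\begin{defi}
The measure $\nu$ is \emph{smooth along} $\alpha\in\Pi$ if $\vf(\alpha^\vee)=\varrho(\alpha^\vee)$ and $\nu^{\{\alpha\}}_\xi$ is round for almost every $\xi$.
\end{defi}

\begin{lema}\label{l:weyl}
If $\nu$ is smooth along $\alpha$ and $\bar\nu$ is smooth along $\alpha\circ\ii$, then $m$ is invariant under the representatives in $K$ of the reflection in $\ker\alpha$.
\end{lema}

\begin{proof}
Take $J=\{\alpha\}$. By Remark \ref{o:round}, the conditional measures of $\nu_y$ on the cosets of $\bN\cap L$ are all proportional to $e^{\vf(b^+(\bn))}d\lambda_J(\bn P)$. Here $b^+(\bn)\in\R\alpha^\vee$, so $\vf$ can be replaced by $\varrho$, and this is the Haar measure of $\bN\cap L$. Hence $m$ is invariant under $\bN\cap L$, and by symmetry under $N\cap L$. These two groups and $M$ generate a group containing the reflection.
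\end{proof}

The next proposition says that, unless $\nu$ is smooth, a definite part of each long shadow along a wall is atypical.

\begin{prop}\label{p:wall}
Suppose that $\nu$ is not smooth along $\alpha$, and let $R'$ be admissible for $R$. There exists $\delta>0$ with the following property. For every Lusin set $E$ and every $D>0$ there exists $D'$ such that, if $\g=ce^vc'^{-1}\in\G$ with $c,c'\in G_R$, $v\in\fa^+$, $\alpha(v)\leq D$ and $\|v\|\geq D'$, then
$$\nu\{\xi\in c'\bN_{R'}P:\g\xi\notin E\}>\delta.$$
\end{prop}

\begin{proof}
Suppose that no $\delta$ works.

\emph{Step 1: $\nu$ is a product in some chart.} Fix $\delta$. There are a Lusin set $E$ and elements $\g_n=c_ne^{v_n}c_n'^{-1}$ violating the inequality, with $\alpha(v_n)$ bounded and $\|v_n\|\to\infty$. Along a subsequence, there is $J\neq\Pi$ containing $\alpha$ such that $\beta(v_n)$ is bounded for $\beta\in J$ and tends to infinity for $\beta\notin J$. Moving a bounded factor into $c_n$, we may assume that $v_n\in\fa_J$ and that $c_n$ converges.

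For $c\in G$ and $\xi\in c\bN P$, write $\xi=c\bar uz$ with $\bar u\in\bar U$ and $z\in Z_J$. Then $\lambda_c(\xi)=(c\bar u)^{-1}\star\nu^J_\xi$ is a probability on $Z_J$. If $\xi=c_n'\bar uz$ lies in $c_n'\bN_{R'}P$, then $\g_n\xi=c_n\bar u_nz$, where $\bar u_n=e^{v_n}\bar ue^{-v_n}$ tends uniformly to the identity. Since $e^{v_n}$ acts trivially on measures on $Z_J$, almost everywhere
$$\lambda_{c_n'}(\xi)=(c_n\bar u_n)^{-1}\star\nu^J_{\g_n\xi}.$$
The images of the points $\g_n\xi$ in $G/P_J$ converge uniformly to one point, and on $E$ the measure $\nu^J$ is a continuous function of this image. So for $n$ large, outside a subset of $c'_n\bN_{R'}P$ of measure at most $\delta$, the map $\lambda_{c'_n}$ oscillates by less than $\delta$, for a fixed metric on the space of probabilities.

Now let $\delta\to0$ and use compactness. We obtain $J\neq\Pi$ containing $\alpha$, an element $c\in G_R$ and a probability $\lambda$ on $Z_J$ such that
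\begin{equation}\label{e:prod}
\nu^J_\xi=(c\bar u)\star\lambda\quad\text{for almost every }\xi=c\bar uz\text{ in }B=c\bN_{R'}P.
\end{equation}

\emph{Step 2: the stabilizer of $\lambda$ is large.} Let $H$ be the stabilizer of $\lambda$ in $L$. It is closed; let $\mathfrak h$ be its Lie algebra. Let $\ell:\bar ULU\to L$ be the projection, a rational map on $G$. Comparing (\ref{e:prod}) at $\xi$ and at $\g\xi$ gives
\begin{equation}\label{e:H}
\ell(c^{-1}\g c\bar u)\in H
\end{equation}
for almost every $\xi=c\bar uz\in B\cap\g^{-1}B$. By continuity this holds for every $\xi\in\Lambda\cap B\cap\g^{-1}B$.

Fix $\xi_0\in\Lambda\cap B$. Finitely many translates of $\G_0=\{\g\in\G:\g\xi_0\in B\}$ cover $\G$, so $\G_0$ is Zariski dense. By (\ref{e:H}), $H$ is Zariski dense in $L$, and thus $\mathfrak h$ is an ideal of $\mathfrak l$.

Suppose that a simple ideal $\mathfrak s$ of $\mathfrak l$ is not contained in $\mathfrak h$. Then $[\mathfrak h,\mathfrak s]=0$, so $\Ad(\cdot)|_{\mathfrak s}$ is locally constant on $H$. Put $q(g)=\Ad(\ell(g))|_{\mathfrak s}$. For $\g\in\G_0$, the rational map $\xi\mapsto q(c^{-1}\g c\bar u)$ is constant on a neighborhood of $\xi_0$ in $\Lambda$, hence constant. Since $\G_0$ is Zariski dense, $q(g\bar u)=q(g)$ whenever both sides are defined.

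Apply this to $g=\exp(s\mathsf X)$ and $\bar u=\exp(t\mathsf Y)$, with $\mathsf X\in\mathfrak u$ and $\mathsf Y\in\bar{\mathfrak u}$, and differentiate in $t$ and $s$ at $0$. The $\mathfrak l$-component of $[\mathsf X,\mathsf Y]$ centralizes $\mathfrak s$. So $[\mathsf X,\mathsf Y]$ is orthogonal to $\mathfrak s=[\mathfrak s,\mathfrak s]$ for the Killing form. This form puts $\mathfrak u$ and $\bar{\mathfrak u}$ in duality, whence $[\mathfrak s,\mathfrak u]=[\mathfrak s,\bar{\mathfrak u}]=0$. Then $\mathfrak s$ is a proper ideal of $\mathfrak g$, which is impossible.

\emph{Step 3.} We have shown that $H$ contains the connected group with Lie algebra $[\mathfrak l,\mathfrak l]$. Its intersection with $K$ is transitive on $Z_J$, so $\lambda=\lambda_J$. It also contains the elements $e^{\beta^\vee}$, $\beta\in J$, so Remark \ref{o:round} applies. By (\ref{e:prod}), $\nu^J_\xi$ is round almost everywhere on $B$, hence on $\G B=\F$. Thus $\nu$ is smooth along $\alpha$, a contradiction.
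\end{proof}

\subsubsection*{The Poincar\'e series along an edge}

\begin{prop}\label{p:tube}
Suppose that $\G$ is not a lattice and admits a $\vf$-conformal measure. There exist a unit vector $\mathsf e\in\fa^+$ and $C>0$ such that, for every affine line $\mathsf L$ parallel to $\mathsf e$,
$$\sum_{\g\in\G:\ d(a(\g),\mathsf L)\leq1}e^{-\vf(a(\g))}\leq C.$$
\end{prop}

\begin{proof}
If $\vf=\varrho$, use Theorem \ref{t:gap}. Otherwise $\nu$ fails to be smooth along some $\alpha$. Since $r\geq2$, there is a unit vector $\mathsf e\in\fa^+\cap\ker\alpha$. Put $R=4R_0+4$, and let $\G_1$ be the set of $\g$ such that $\|a(\g)-t_\g\mathsf e\|\leq R$ for some $t_\g\geq0$.

Let $E_0$ be a Lusin set. By Proposition \ref{p:wall} and (\ref{e:sh}), there is a finite set $\Phi\subset\G_1$ such that
$$\nu(\Sh_R(\g)-E_0)\geq c\,e^{-\vf(a(\g))}\quad\text{for }\g\in\G_1-\Phi,$$
where $c>0$ does not depend on $E_0$. If $\g,\g'\in\G_1$ have intersecting shadows and $t_\g\leq t_{\g'}$, then $\Sh_R(\g')\subset\Sh_{7R}(\g)$, since the distance between two rays from $o$ is increasing. Select disjoint shadows greedily, in order of increasing $t_\g$. By Lemma \ref{l:sh}, the union of the $\Sh_R(\g)$, $\g\in\G_1-\Phi$, then has measure $O(\nu(\F-E_0))$. Choose $E_0$ so that the complement $E$ of this union has $\nu(E)\geq1-\eps_0$.

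Let $a(\g)$ and $a(\g')$ be within $1$ of $\mathsf L$, ordered so that $\|a(\g')-a(\g)-t\mathsf e\|\leq2$ with $t\geq0$. Suppose that $\xi\in\Sh_{R_0}(\g)\cap\Sh_{R_0}(\g')$, and write $\g^{-1}\xi=kM$. By (\ref{e:asym}), $d(ke^{t\mathsf e}o,\g^{-1}\g'o)\leq2R_0+2$. So $\g^{-1}\g'\in\G_1$ and $\g^{-1}\xi\in\Sh_R(\g^{-1}\g')$. If moreover $\xi\in\g E$, this forces $\g^{-1}\g'\in\Phi$. Hence the sets $\Sh_{R_0}(\g)\cap\g E$, for $\g$ in our sum, cover each point at most $\#\Phi$ times. Lemma \ref{l:sh} concludes.
\end{proof}

\section{Rank rigidity}\label{s:rig}

In this section $m$ is positively recurrent. For $Z\subset\Omega$ and $x\in\Omega$, put
$$Z_x=\{v\in\fa:xe^v\in Z\},\qquad n_x(t)=|Y_x\cap B_t|.$$
We will prove the following, with no positivity assumption on $\vf$.

\begin{prop}\label{p:rig}
If $\G$ is not a lattice, then $n_x(t)=O(t)$ for almost every $x$.
\end{prop}

Constants may depend on the point under consideration, and estimates are for $t$ large.

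\subsubsection*{Counting returns}

We also write $T$ for the bijection $v\mapsto v+\tau(xe^v)$ of $Y_x$. For almost every $x$ it preserves Lebesgue measure. Indeed, in the coordinates $(y,v)=(xe^v,v)$ it becomes $(y,v)\mapsto(Ty,v+\tau(y))$, which preserves $m\otimes\Leb$.

\begin{lema}\label{l:max}
Let $\mathfrak b\neq0$ be a subspace of $\fa$, and put $A_tf(x)=\int_{\mathfrak b\cap B_t}f(xe^v)dv$. Let $f,g,f_k$ be nonnegative integrable functions on $\Omega$, with $f_k\downarrow0$. For almost every $x$ such that $A_tg(x)>0$ for some $t$,
$$\limsup_{t\to\infty}\frac{A_tf(x)}{A_{2t}g(x)}<\infty,\qquad\lim_{k\to\infty}\limsup_{t\to\infty}\frac{A_tf_k(x)}{A_{2t}g(x)}=0.$$
\end{lema}

\begin{proof}
Let $f^*=\sup_tA_tf/A_tg$. The ratio maximal inequality (Becker \cite{Be}, see also \cite{H}), a consequence of Besicovitch's covering lemma, states that $\int_{\{f^*>s\}}g\,dm\leq C\|f\|_1/s$. So $f^*<\infty$ and $f_k^*\downarrow0$ almost everywhere on $\{g>0\}$. Almost every $x$ as in the statement has a translate $xe^v$, $v\in\mathfrak b$, at which this holds. Finally $B_t\subset v+B_{t+\|v\|}\subset B_{2t}$.
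\end{proof}

Let $\tau_j$, $j\in\mathbb Z$, be the Birkhoff sums of $\tau$, so that $T^jy=ye^{\tau_j(y)}$. Let $Y(C)$ be the set of $y\in Y$ such that, for all $j\geq1$ and both signs, $\|\tau_{\pm j}(y)\|\leq Cj$ and at least three quarters of the points $T^{\pm1}y,\dots,T^{\pm j}y$ lie in $\Omega_C$. By Birkhoff's theorem these sets increase to a conull subset of $Y$. By Lemma \ref{l:max}, for almost every $x$ and every large $C$ there is $c>0$ with
\begin{equation}\label{e:YC}
|Y(C)_x\cap B_{2t}|\geq c\,n_x(t).
\end{equation}

A \emph{vanishing sequence} is a decreasing sequence of sets $Z_k\subset\Omega$ of finite measure, with null intersection.

\begin{lema}\label{l:slab}
Let $(Z_k)$ be a vanishing sequence, $\alpha\in\Pi$ and $D>0$. For almost every $x$ there is $C$ such that
$$\lim_{k\to\infty}\limsup_{t\to\infty}\frac{t\,|\{v\in(Z_k)_x\cap B_t:|\alpha(v)|\leq D\}|}{n_x(Ct)}=0.$$
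\end{lema}

\begin{proof}
Take an integer $C_0$ such that $W_t=\{v\in Y(C_0)_x\cap B_{3t}:|\alpha(v)|\leq C_0\}$ has positive measure for large $t$. Let $\mathsf e=\alpha^\vee/2$. Apply Lemma \ref{l:max} to $\mathfrak b=\ker\alpha$ and
$$f_k(y)=\int_{-D}^D\mathbf 1_{Z_k}(ye^{s\mathsf e})ds,\qquad g(y)=\int_{-C_0}^{C_0}\mathbf 1_{Y(C_0)}(ye^{s\mathsf e})ds.$$
This gives the statement with $t|W_t|$ as denominator. The sets $T^jW_t$, $0\leq j\leq t$, lie in $Y_x\cap B_{(3+C_0)t}$. They cover each point at most $2C_0+1$ times, since $\alpha(\tau)\geq1$. Hence $t|W_t|\leq(2C_0+1)n_x((3+C_0)t)$.
\end{proof}

\begin{lema}\label{l:leaf}
For almost every $y$ and $\nu_y$-almost every $\bn$, there is $C$ such that $n_{y\bn}(t)\leq Cn_y(Ct)$.
\end{lema}

\begin{proof}
By (\ref{e:YC}), for a suitable $C_0$ the set $W=Y(C_0)_{y\bn}\cap B_{2t}$ has measure at least $c\,n_{y\bn}(t)$. There is $j_0=O(t)$ such that $T^{-j}W\subset-\fa^+$ for $j\geq j_0$. Each $v\in W$ has $T^{-j}v\in(\Omega_{C_0})_{y\bn}$ for at least half of the integers $j\in(j_0,2j_0]$. So $(\Omega_{C_0})_{y\bn}\cap(-\fa^+)\cap B_{Ct}$ has measure at least $|W|/2$, for some $C$. By (\ref{e:asym}) this set lies in $(\Omega_R)_y$, where $R=C_0+d(o,\bn o)$. Lemma \ref{l:max} bounds its measure by $O(n_y(2Ct))$.
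\end{proof}

\begin{lema}\label{l:bad}
Fix $R',D,\delta>0$ and a vanishing sequence $(Z_k)$. Put $\mathscr W=\{s\in\fa^+:\min_\Pi\alpha(s)\leq D\}$ and
$$\Bad_k(y)=\big\{s\in\mathscr W:\nu_y\{\bn\in\bN_{R'}:y\bn e^{-s}\in Z_k\}>\delta\big\}.$$
For almost every $y$ there is $C$ such that
$$\lim_{k\to\infty}\limsup_{t\to\infty}\frac{t\,|\Bad_k(y)\cap B_t|}{n_y(Ct)}=0.$$
The same holds for $\Bad'_k(y)=\{s\in\mathscr W:\bar\nu_y\{n\in N_{R'}:yne^s\in Z_k\}>\delta\}$.
\end{lema}

\begin{proof}
Put $F_k(\bn,t)=t\,|\{s\in\mathscr W\cap B_t:y\bn e^{-s}\in Z_k\}|$. By the last two lemmas, for almost every $\bn$ one has $\lim_k\limsup_tF_k(\bn,t)/n_y(Ct)=0$ once $C$ is large. Fix $C$ that works outside a subset of $\bN_{R'}$ of measure $\delta/4$. Given $\eps>0$, for $k$ large the inequality $F_k(\bn,t)\leq\eps n_y(Ct)$ holds for all $t\geq k$ and all $\bn\in\bN_{R'}$ outside a set of measure $\delta/2$. Integrating over these $\bn$ gives
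$$\tfrac\delta2\,t\,|\Bad_k(y)\cap B_t|\leq\eps\,\nu_y(\bN_{R'})\,n_y(Ct).$$
The last statement follows by symmetry, with $T^{-1}$ in place of $T$.
\end{proof}

\subsubsection*{Proof of Proposition \ref{p:rig}}

Suppose that $\limsup n_x(t)/t=\infty$ on a set of positive measure. Let $I$ be the set of $\alpha\in\Pi$ such that $\nu$ is smooth along $\alpha$ and $\bar\nu$ is smooth along $\alpha\circ\ii$.

If $I=\Pi$ then $\vf=\varrho$. By Theorem \ref{t:gap}, Lemma \ref{l:sh} and Borel-Cantelli, almost every flag then lies in finitely many shadows of each radius. But if $\G g\in Y(C)$, then $g^+$ lies in infinitely many shadows of some radius. Hence $I\neq\Pi$. We will reach a contradiction by finding many pairs of returns whose difference is near the wall of a root outside $I$.

Fix $x$ with $\limsup n_x(t)/t=\infty$. All parameters below can be taken in countable sets, so we may assume that $x$ is typical for each use of Lemma \ref{l:max}. Choose $s_i\to\infty$ with $n_x(s_i)/s_i\to\infty$, and let $t_i$ maximize $n_x(t)/t^{r+1}$ on $[s_i,\infty)$. From now on $t$ runs through $(t_i)$, and $n=n_x(t)$. Then
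\begin{equation}\label{e:doub}
n/t\to\infty,\qquad n_x(Ct)\leq C^{r+1}n\quad\text{for all }C\geq1.
\end{equation}
By Lemma \ref{l:max}, if $f_k\downarrow0$ are integrable, then for every $C$
\begin{equation}\label{e:few}
\lim_{k\to\infty}\limsup_t\frac1n\int_{B_{Ct}}f_k(xe^v)dv=0.
\end{equation}

\emph{Step 1: two families of returns.} Let $\mathcal V=Y(C_0)_x\cap B_{2t}$, with $C_0$ large. Then $|\mathcal V|\asymp n$. Choose $C_1$ such that all simple roots are bounded by $C_1t$ in absolute value on $B_{(2+C_0)t}$. This ball contains $T^l\mathcal V$ for $0\leq l\leq t$.

Let $w\in K$ represent the longest element of the group generated by the reflections of $I$, with $w=1$ if $I$ is empty. By Lemma \ref{l:weyl}, $m$ is $w$-invariant. So $T'(yw)=(Ty)w$ is a measure preserving bijection of $Yw$, with steps $w^{-1}\tau$. These satisfy $\alpha(w^{-1}\tau)\leq-1$ for $\alpha\in I$, and $\beta(w^{-1}\tau)\geq1$ for $\beta\in\Pi-I$. By Lemma \ref{l:max} we may assume that $|(Y(C_0)w)_x\cap B_{2t}|\asymp n$. Let $\mathcal U_0\subset(Yw)_x$ be the image of this set under $\lceil3C_1t\rceil$ iterations of $T'$. On $\mathcal U_0$ one has $\alpha\leq-2C_1t$ for $\alpha\in I$, and $\beta\geq2C_1t$ for $\beta\notin I$.

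The sets $\{y\in Yw:|Y(k)_y\cap B_k|<1/k\}$ form a vanishing sequence. By (\ref{e:few}), for some fixed $k$ at least half of $\mathcal U_0$ avoids the $k$-th set. Let $\mathcal U$ be the set of points of $Y(k)_x$ within distance $k$ of $\mathcal U_0$. By Fubini, $|\mathcal U|\,|B_k|\geq|\mathcal U_0|/2k$. Thus $|\mathcal U|\asymp n$ and $\mathcal U\subset B_{O(t)}$. For $p\in\mathcal U$, $q\in\mathcal V$ and $0\leq l\leq t$,
\begin{equation}\label{e:sign}
\alpha(T^lq-p)>0\ \text{ for }\alpha\in I,\qquad\beta(T^lq-p)<0\ \text{ for }\beta\notin I.
\end{equation}

\emph{Step 2: crossing a wall.} Consider the triples $(p,q,l)\in\mathcal U\times\mathcal V\times\{0,\dots,\lfloor t\rfloor\}$. Their total measure is comparable to $n^2t$. Let $j$ be the least positive integer with $T^lq-T^{-j}p\in\fa^+$. Then $j=O(t)$. Call
$$v=T^{-j}p,\qquad v'=T^lq$$
the \emph{ends} of the triple. They lie in $Y_x\cap B_{C_2t}$ for a fixed $C_2$. By (\ref{e:sign}) and minimality of $j$, there is $\beta\notin I$ with
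\begin{equation}\label{e:cross}
0\leq\beta(v'-v)<\beta(\tau(xe^v)).
\end{equation}
The triples have two properties.

\begin{itemize}
\item[(a)] If $Z_k\subset Y$ is a vanishing sequence, the upper limit in $t$ of the proportion of triples with an end in $(Z_k)_x$ tends to $0$ as $k\to\infty$.
\item[(b)] If $\mathcal P\subset\fa\times\fa$, the proportion of triples with $(v,v')\in\mathcal P$ is $O(t|\mathcal P|/n^2)$.
\end{itemize}

For (b), there are $O(t^2)$ values of $(j,l)$, and for each of them $(p,q)\mapsto(T^{-j}p,T^lq)$ preserves measure. For (a), the triples with $v'\in Z_x$ have measure $O(nt\,|Z_x\cap B_{C_2t}|)$. Given $(p,q,j)$, at most $O(\|\tau(xe^v)\|)$ values of $l$ satisfy (\ref{e:cross}), because $\beta(T^lq)$ increases by at least $1$ at each step. So the triples with $v\in Z_x$ have measure
$$O\Big(nt\int_{B_{C_2t}}(\|\tau\|\mathbf 1_Z)(xe^v)\,dv\Big).$$
Since $\tau$ is integrable, (a) follows from (\ref{e:few}).

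By (a) and (\ref{e:cross}), we can fix $R$ and $D$ such that at least half of the triples satisfy
\begin{equation}\label{e:pair}
xe^v,\,xe^{v'}\in\Omega_R,\qquad s=v'-v\in\fa^+,\qquad\beta(s)\leq D\text{ for some }\beta\notin I.
\end{equation}

\emph{Step 3: these pairs are bad.} Let $R'$ be admissible for $R$. Let $(E_k)$ and $(\bar E_k)$ be increasing sequences of Lusin sets for $\nu$ and $\bar\nu$, with measures tending to $1$. Consider the vanishing sequence
$$Z_k=\{\G g:g\in G_{R+R'},\ g^+\notin E_k\text{ or }g^-\notin\bar E_k\}.$$
We claim that, for $\delta$ small in Lemma \ref{l:bad} and for each $k$, there is $D_k$ such that (\ref{e:pair}) and $\|s\|\geq D_k$ imply
\begin{equation}\label{e:isbad}
s\in\Bad_k(xe^{v'})\quad\text{or}\quad s\in\Bad'_k(xe^v).
\end{equation}

Write $xe^v=\G c$ and $xe^{v'}=\G c'$ with $c,c'\in G_R$, so that $\g=ce^sc'^{-1}\in\G$. For $\bn\in\bN_{R'}$, the point $xe^{v'}\bn e^{-s}$ is represented by $ce^s\bn e^{-s}\in G_{R+R'}$, whose forward flag is $\g c'\bn P$. It thus lies in $Z_k$ whenever $\g c'\bn P\notin E_k$. On $\bN_{R'}$ the density defining $\nu_{\G c'}$ is bounded below. So if $\nu$ is not smooth along $\beta$, Proposition \ref{p:wall} gives the first alternative. Otherwise $\bar\nu$ is not smooth along $\beta\circ\ii$, and the same argument for $\g^{-1}=(c'w_0)e^{\ii s}(cw_0)^{-1}$ gives the second.

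\emph{Step 4: bad pairs are rare.} Let $Y_C$ be the set of $y\in Y$ for which both conclusions of Lemma \ref{l:bad} hold with the constant $C$. By (a), fix $C$ such that less than a tenth of the triples have an end outside $(Y_C)_x$. Let $\eps>0$, and let $Y_{C,k}$ be the set of $y\in Y_C$ such that
$$t'\,|(\Bad_k(y)\cup\Bad'_k(y))\cap B_{t'}|\leq\eps\,n_y(Ct')\quad\text{for all }t'\geq k.$$
These sets increase to $Y_C$. By (a) again, fix $k$ such that less than a tenth of the triples have an end in $(Y_C-Y_{C,k})_x$.

Let $\mathcal P$ be the set of pairs $(v,v')$ of points of $(Y_{C,k})_x\cap B_{C_2t}$ that satisfy (\ref{e:pair}). At least $3/10$ of the triples have their ends in $\mathcal P$. The pairs with $\|s\|<D_k$ have measure $O_k(n)$. For the others we use (\ref{e:isbad}) and the definition of $Y_{C,k}$, with $t'=2C_2t$. If $y=xe^v$ with $v\in B_{C_2t}$, then $n_y(Ct')\leq n_x(Ct'+C_2t)=O(n)$ by (\ref{e:doub}). Hence
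$$|\mathcal P|\leq O_k(n)+O(\eps n^2/t),$$
where the last constant depends neither on $\eps$ nor on $k$. By (b), $3/10\leq O_k(t/n)+O(\eps)$. Since $n/t\to\infty$, this is false for small $\eps$. The proposition is proved.\qed

\section{The Weyl chamber flow}\label{s:flow}

In this section the hypotheses of Theorem B hold, and $\G$ is not a lattice.

\subsubsection*{The direction of the returns}

For $\xi=kM$, put $\Ret_R(\xi)=\{v\in\fa^+:d(ke^vo,\G o)\leq R\}$.

\begin{lema}\label{l:dir}
There exists $u\in\inte\fa^+$ such that, for $\nu$-almost every $\xi$:
\begin{itemize}
\item[i)] for every $R$, one has $|\Ret_R(\xi)\cap B_t|=O(t)$;
\item[ii)] for some $R$, one has $\liminf|\Ret_R(\xi)\cap B_t|/t>0$;
\item[iii)] for every $R$ and every open cone $\C\ni u$, one has $|(\Ret_R(\xi)\cap B_t)-\C|=o(t)$.
\end{itemize}
\end{lema}

\begin{proof}
Let $x=\G g$. By (\ref{e:asym}), each of the sets $\Ret_R(g^+)$ and $(\Omega_R)_x\cap\fa^+$ is contained in the other after increasing $R$. So i) follows from Proposition \ref{p:rig} and Lemma \ref{l:max}. For ii), iterate $T$ on a bounded subset of $Y(C)_x$ of positive measure. The iterates have bounded overlap.

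For iii), let $\ell$ be the sum of the simple roots. Each $T$-orbit in $Y_x$ meets the set $\{v\in Y_x:\ell(v)\leq s<\ell(Tv)\}$ exactly once. So the measure $\omega(x)$ of this set is independent of $s$, and $\omega$ is $\exp\fa$-invariant.

We check that $\omega$ is finite. Let $W$ be a bounded part of this set for $s=0$. Since $\tau\in\fa^+$, the orbits of $W$ cross the levels $s\in[0,t]$ from points of $B_{Ct}$, where $C$ only depends on $G$. Integrating in $s$ gives
$$t|W|\leq\int_{B_{Ct}}(\mathbf 1_Y\,\ell\circ\tau)(xe^v)dv.$$
By Lemma \ref{l:max} and Proposition \ref{p:rig} the right hand side is $O(t)$, with a constant independent of $W$.

Fix $R$. For $y\in Y$ put
$$f_D(y)=|\{v\in(\Omega_R)_y:0\leq\ell(v)<\ell(\tau(y)),\ \|v\|\geq D\}|.$$
By Fubini and invariance of $m$, the integral of $f_0$ on $Y\cap\{\omega\leq C\}$ equals the integral of $\omega$ on $\Omega_R\cap\{\omega\leq C\}$, which is finite. So the limits of the Birkhoff averages of $f_D$ tend to $0$ almost everywhere as $D\to\infty$. Each point of $(\Omega_R)_y\cap B_t$ is, for some $|j|=O(t)$, either counted by $f_D(T^jy)$ or within $D$ of $\tau_j(y)$. Moreover $\tau_j(y)/j$ tends to a vector $u(y)\in\inte\fa^+$ as $j\to\pm\infty$. Therefore the part of $(\Omega_R)_y\cap B_t$ outside $\pm\C$ has measure $o(t)$, for every open cone $\C\ni u(y)$.

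This property passes to the whole $\exp\fa$-orbit of $y$, so it attaches a ray to almost every $\G g$. By ii) and (\ref{e:asym}) the ray is determined by $g^+$. By symmetry it is also determined by $g^-$. Any two flags are transverse to a common set of flags of positive $\bar\nu$-measure. By Fubini the ray is almost everywhere constant.
\end{proof}

The vector $u$ lies in the limit cone, and we normalize it by $\vf(u)=1$. Put $v^\perp=v-\vf(v)u$, and normalize Lebesgue measures by $dv=d\vf(v)\,dv^\perp$. From now on $\C$ denotes an open cone containing $u$, such that $\vf$ and the simple roots are positive on $\overline\C-\{0\}$.

Call a compact set $E\subset\F$ \emph{uniform} if i), ii) and iii) hold uniformly on $E$. By Egorov's theorem there are uniform sets of measure close to $1$, and finite unions of uniform sets are uniform. Put $\Omega_R(E)=\{\G g:g\in G_R,\ g^+\in E\}$. The next lemma puts no condition on the backward flag, which is essential for counting.

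\begin{lema}\label{l:cone}
Given a uniform set $E$, a radius $R$ and a cone $\C$, there is $D$ such that, if $x$ and $xe^v$ lie in $\Omega_R(E)$ and $\|v\|\geq D$, then $v\in\pm\C$.
\end{lema}

\begin{proof}
Let $\xi,\xi'\in E$ be the forward flags of representatives in $G_R$ of $x$ and $xe^v$. Suppose that $v\notin\pm\C$ and that $t=\|v\|$ is large. Then $d(v,\R u)\geq\theta t$, with $\theta>0$ depending on $\C$. Choose $L_1$ such that $v+v'\in\fa^+$ for all $v'\in\C-B_{L_1t}$. By i) and ii), there are $R_1$ and $L_2$ such that $\Ret_{R_1}(\xi')\cap(B_{L_2t}-B_{L_1t})$ has measure at least $2t$. Choose a cone $\C'\subset\C$ so narrow that $\C'\cap B_{(L_2+1)t}$ is within $\theta t/3$ of $\R u$. These choices do not depend on $x$ or $v$.

By iii) for $\xi'$, the points $v'$ of this set that lie in $\C'$ have measure at least $t$. For each of them $v+v'\notin\C'$, while $v+v'\in\Ret_{R_1+2R}(\xi)$ by (\ref{e:asym}). This contradicts iii) for $\xi$.
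\end{proof}

In particular, uniformly in $x\in\Omega$ and $t\in\R$,
\begin{equation}\label{e:diam}
\{v\in\Omega_R(E)_x:|\vf(v)-t|\leq1\}\quad\text{has bounded diameter.}
\end{equation}

\begin{lema}\label{l:sphere}
Let $\G_t=\{\g\in\G:|\vf(a(\g))-t|\leq1\}$. If $E$ is uniform, the sets $\Sh_R(\g)\cap\g E$, $\g\in\G_t$, have multiplicity bounded independently of $t$. Moreover
$$\sup_t\sum_{\g\in\G_t}e^{-\vf(a(\g))}<\infty,\qquad\lim_{t\to\infty}\sum_{\g\in\G_t,\ a(\g)\notin\C}e^{-\vf(a(\g))}=0.$$
\end{lema}

\begin{proof}
If $kM\in\Sh_R(\g)\cap\g E$, then $\G ke^{a(\g)}\in\Omega_R(E)$. For fixed $k$, (\ref{e:diam}) confines $a(\g)$, and hence $\g o$, to a set of bounded diameter. This bounds the multiplicity, and Lemma \ref{l:sh} bounds the first sum. Let $E'\supset E$ be uniform. For $t$ large and $a(\g)\notin\C$, the set $\Sh_R(\g)\cap\g E$ misses $E'$, by Lemma \ref{l:cone}. So the upper limit of the second sum is $O(\nu(\F-E'))$, for every $E'$.
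\end{proof}

\subsubsection*{Ergodicity}

\begin{lema}\label{l:dens}
Let $\nu(E_1)>0$ and $R,\delta>0$. There exist $\g\in\G$, with $a(\g)\in\C$ arbitrarily large, such that $\nu(\Sh_R(\g)-E_1)\leq\delta e^{-\vf(a(\g))}$.
\end{lema}

\begin{proof}
We may shrink $E_1$ and enlarge $R$, so assume that $E_1$ is uniform and satisfies ii) with radius $R/2$. Let $V\supset E_1$ be open. Consider the $\g$ with $a(\g)\in\C$ and $t_0\leq\vf(a(\g))\leq t$ whose shadow meets $E_1$. For $t_0$ large these shadows are so small that they lie in $V$. For $t$ large, each point of $E_1$ lies in at least $ct$ of them, by ii) and iii). So the sum $\Sigma$ of their weights $e^{-\vf(a(\g))}$ is at least $c't$, with $c'>0$ independent of $V$ and $t_0$.

Let $E$ be uniform, and split each shadow according to $\g E$. Lemmas \ref{l:sh} and \ref{l:sphere} give
$$\sum\nu(\Sh_R(\g)-E_1)\leq C_R\,\nu(\F-E)\,\Sigma+C_{R,E}\,t\,\nu(V-E_1).$$
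Choosing first $E$ and then $V$ makes this at most $\delta\Sigma$.
\end{proof}

The next proof is the essential value argument used by Roblin \cite{R}, and by Lee-Oh \cite{LO} for Anosov groups.

\begin{lema}\label{l:erg}
The action $\g(\xi,s)=(\g\xi,s+\vf(\sigma(\g,\xi)))$ on $(\F\times\R,\nu\otimes\Leb)$ is ergodic.
\end{lema}

\begin{proof}
Let $\nu(E_1)>0$. By Lemma \ref{l:dens} and (\ref{e:sh}), there are $\g_n=k_ne^{a(\g_n)}l_n$, with $a(\g_n)\to\infty$ in $\C$ and $l_n\to l$, such that
\begin{equation}\label{e:zoom}
\nu\{\xi\in B:\g_n\xi\notin E_1\}\to0\quad\text{for every compact }B\subset l^{-1}\bN P.
\end{equation}
If $E_1$ is invariant, it is thus conull in $l^{-1}\bN P$, and hence in $\F$. So $\nu$ is ergodic.

It remains to show that a bounded invariant function $H(\xi,s)$ does not depend on $s$. After a convolution we may assume it is uniformly Lipschitz in $s$. The Jordan projections of the loxodromic elements of $\G$ generate a dense subgroup of $\fa$ (Benoist \cite{B2}). So it suffices to prove that $H(\xi,\cdot)$ has period $p=\vf(\sigma(\g_0,\xi_0))$, for each loxodromic $\g_0\in\G$ with attracting point $\xi_0$.

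Otherwise there are $s\in\R$ and a set $E_1$ of positive measure such that $H(E_1,s)$ and $H(E_1,s+p)$ are at positive distance. Take $\g_n$ as in (\ref{e:zoom}), and conjugate $\g_0$ in $\G$ so that $\xi_0\in l^{-1}\bN P$. By (\ref{e:contr}), for $\xi$ near $\xi_0$ and $n$ large,
$$\sigma(\g_n\g_0\g_n^{-1},\g_n\xi)=\sigma(\g_n,\g_0\xi)+\sigma(\g_0,\xi)-\sigma(\g_n,\xi)$$
is as close as we wish to $\sigma(\g_0,\xi_0)$. Since $\xi_0\in\Lambda$, (\ref{e:zoom}) gives a set of such $\xi$, of positive measure, with $\g_n\xi$ and $\g_n\g_0\xi$ both in $E_1$. This contradicts the invariance of $H$ under $\g_n\g_0\g_n^{-1}$.
\end{proof}

\subsubsection*{Mixing}

We now work on $\G\backslash G/M$. For $F\in L^1(m)$ put $\bar F(x)=\int_{\ker\vf}F(xe^z)dz$. Call $F$ \emph{tame} if it is bounded and supported on some $\Omega_R(E)$ with $E$ uniform. Tame functions are dense in $L^1(m)$, and by (\ref{e:diam}) $\bar F$ is bounded when $F$ is tame.

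Choose an increasing sequence of sets $\Omega_R(E)$ with conull union. For almost every $x$, take the first of them whose set of returns $\{z\in\ker\vf:xe^z\in\Omega_R(E)\}$ has positive measure, and let $\zeta(x)$ be the barycenter of this bounded set. Then $\zeta(xe^z)=\zeta(x)-z$. With $\X=\{\zeta=0\}$, the map $(p,z)\mapsto pe^z$ identifies $\X\times\ker\vf$ with a conull set. By invariance, $m=\bar m\otimes\Leb$ for a $\sigma$-finite measure $\bar m$, and $\bar m(\bar F)=m(F)$. Put
$$S_t(p)=\zeta(pe^{tu}),\qquad\kappa_t=tu+S_t,\qquad\psi_tp=pe^{\kappa_t(p)}.$$
The flow $\psi$ preserves $\bar m$, and $\exp\fa$ acts as in Theorem B. That theorem follows from the next proposition.

\begin{prop}\label{p:mix}
The measure $\bar m$ is finite and mixing. Moreover, let $W$ be bounded and uniformly continuous on $\ker\vf$, and put $W_t=W(S_t/\sqrt t)$. If $F_0\in L^1(m)$ and $F$ is tame, then
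$$\int\bar F_0\,(\bar F\circ\psi_t)\,W_t\,d\bar m=\frac{m(F_0)\,m(F)\,\bar m(W_t)}{|\bar m|^2}+o(1).$$
\end{prop}

\begin{proof}
As in Babillot \cite{Ba}, we show that every weak-star limit $H\in L^\infty(\bar m)$ of $(\bar F\circ\psi_t)W_t$, as $t\to\infty$, is constant. View functions on $\X$ as functions on $G$. Let $\mathcal K=\{g\in G_R:g^+\in E\}$ with $E$ uniform. By (\ref{e:diam}), the image of $\tilde m|_{\mathcal K}$ on $\X$ is at most $C\bar m$.

Let $F'$ be continuous with compact support. For $g=ke^bn\in K\exp(\fa)N$, put
$$\Phi_t(g)=\int_{v\in\C,\ \vf(v)=t+\vf(b)}F'(\G ke^v)\,W(v^\perp/\sqrt t)\,dv^\perp.$$
This only depends on $(g^+,\vf(b^+(g)))$. We claim that
\begin{equation}\label{e:stable}
(\bar F'\circ\psi_t)W_t-\Phi_t\to0\quad\text{in }L^1(\mathcal K).
\end{equation}

After replacing $v$ by $b+v$ in $\Phi_t$, both terms are integrals over $\{\vf(v)=t\}$. By (\ref{e:asym}), both integrands vanish unless $\G ge^v$ lies in a fixed $\Omega_{R_1}$. The image of $\tilde m|_{\mathcal K}\otimes dv^\perp$ under $(g,v)\mapsto\G ge^v$ is at most $Cm$, for every $t$. So we may discard a set of pairs $(g,v)$ of arbitrarily small measure, and assume that $\G ge^v\in\Omega_{R_1}(E')$ with $E'$ uniform, and that $\zeta(\G g)$ and $\zeta(\G ge^v)$ are bounded. Then $v/t\to u$ by Lemma \ref{l:cone}, so $ge^v=ke^{b+v}(e^{-v}ne^v)$ is asymptotic to $ke^{b+v}$. Also
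\begin{equation}\label{e:S}
v^\perp=S_t+\zeta(\G g)-\zeta(\G ge^v)=S_t+O(1).
\end{equation}
The integrands thus differ by $o(1)$, which proves (\ref{e:stable}).

The functions of $(g^+,\vf(b^+(g)))$ form a closed subspace of $L^1(\mathcal K)$. By (\ref{e:stable}), the distance from $H$ to this subspace is $O(\|F-F'\|_1)$, and hence zero. The sets $\mathcal K$ exhaust $G$ up to a null set. So $H$ is a $\G$-invariant function on $\F\times\R$, and it is constant by Lemma \ref{l:erg}.

Take first $W=1$. If $\bar m$ were infinite, the integrable constant $H$ would vanish. By approximation in $L^1$, we would get $\int_{\mathcal K}\bar F\circ\psi_t\,d\tilde m\to0$ for $F=\mathbf 1_{\Omega_{R_1}}$ and every $R_1$. Averaging in $t$, this contradicts ii) and iii) of Lemma \ref{l:dir}. So $\bar m$ is finite and $H=m(F)/|\bar m|$. By density, $\psi$ is mixing.

For general $W$, the constant $|\bar m|H$ is the limit of $\int\bar F\,(W_t\circ\psi_{-t})\,d\bar m$ along the given sequence. For fixed $s$, the difference
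$$S_t\circ\psi_{s-t}-S_t\circ\psi_{-t}=S_s-S_s\circ\psi_{-t}$$
is bounded in probability. So the weak limits of $W_t\circ\psi_{-t}$ are $\psi$-invariant, hence constant. The last integral is therefore $m(F)\bar m(W_t)/|\bar m|+o(1)$, as required.
\end{proof}

\section{The orbital counting problem}\label{s:count}

\subsubsection*{Arbitrary Zariski-dense groups}

The next lemma is due to Quint \cite{Q2} when $u_\G$ is regular. We also need it when $u_\G$ lies on a wall.

\begin{lema}\label{l:exist}
There exists a $\Theta$-conformal measure on $\F$.
\end{lema}

\begin{proof}
Following Patterson \cite{P}, choose a positive nondecreasing function $f$, with $f(t+1)/f(t)\to1$, such that the series of general term $c_s(\g)=f(\|a(\g)\|)e^{-s\|a(\g)\|}$ converges for $s>h$ and diverges at $s=h$. Let $\nu$ be a weak limit, as $s\downarrow h$, of the normalizations of $\sum c_s(\g)\g_*\lambda_\Pi$, where $\lambda_\Pi$ is the $K$-invariant probability. In the limit, only large $\g$ with $a(\g)/\|a(\g)\|$ near $u_\G$ contribute.

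Let $\g_n=k_ne^{a(\g_n)}l_n\to\infty$, with $k_n\to k$ and $a(\g_n)/\|a(\g_n)\|\to u_\G$. Then $\g_no$ tends to the endpoint of the ray $ke^{tu_\G}o$. Evaluating the Busemann function of this ray gives, for fixed $g\in\G$,
$$h\big(\|a(g\g_n)\|-\|a(\g_n)\|\big)\to\Theta(\sigma(g,kM)).$$
Let $J$ be the set of simple roots vanishing on $u_\G$. The function $\Theta(\sigma(g,\cdot))$ factors through $G/P_J$, and the image of $(\g_n)_*\lambda_\Pi$ on $G/P_J$ tends to the Dirac mass at $kP_J$. Hence $c_s(g\g)/c_s(\g)$ is close to $e^{-\Theta(\sigma(g,\xi))}$ for $\g_*\lambda_\Pi$-most $\xi$, when $\g$ contributes and $s$ is near $h$. In the limit $g_*(e^{-\Theta(\sigma(g,\cdot))}\nu)=\nu$, which is conformality.
\end{proof}

\begin{proof}[Proof of Theorem A]
Apply Proposition \ref{p:tube} to $\Theta$, and let $V\subset\fa$ be a plane containing $\mathsf e$ and $u_\G$. If $0<\|v\|\leq t$, then
$$\|v\|-\langle u_\G,v\rangle\geq\frac{d(v,\R u_\G)^2}{2\|v\|}\geq\frac{d(v,V)^2}{2t}.$$
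Cover $\fa$ by tubes of radius $1$ parallel to $\mathsf e$, centered at the points $z$ of a lattice of $\mathsf e^\perp$. We obtain
$$\sum_{\|a(\g)\|\leq t}e^{-h\|a(\g)\|}\leq C\sum_{\|z\|\leq t+1}\exp\Big(-\frac{h\max(d(z,V)-1,0)^2}{2t}\Big).$$
The line $V\cap\mathsf e^\perp$ contributes a factor $O(t)$, and each of the other $r-2$ directions a factor $O(\sqrt t)$. Finally, $h\int_0^te^{-hs}\mathcal N(s)ds$ is at most the left hand side.
\end{proof}

\subsubsection*{Positively recurrent groups}

We deduce counting from mixing by the method of Margulis and Roblin \cite{R}, as in \cite{S}. Lemma \ref{l:sphere} takes the place of transversality.

\begin{prop}\label{p:count}
Assume the hypotheses of Theorem C. Let $f,f'\in C(\F)$ and $\theta\in C_c(\R)$, and let $W$ be as in Proposition \ref{p:mix}. Put $\theta_t(v)=\theta(\vf(v)-t)W(v^\perp/\sqrt t)$. Then
$$\sum_{\g\in\G}e^{-\vf(a(\g))}\theta_t(a(\g))f(\g^+)f'(\g^-)=\frac{\nu(f)\,\bar\nu(f')\,\bar m(W_t)}{|\bar m|^2}\int\theta+o(1).$$
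\end{prop}

\begin{proof}
Choose nonnegative $p,q\in C_c(\F^{(2)})$ with $\int p(\eta,\xi)d\bar\nu(\eta)=1$ for all $\xi$, and $\int q(\eta,\xi)d\nu(\xi)=1$ for all $\eta$. This is possible because $\Lambda$ is Zariski dense. Let $\chi\geq0$ be continuous on $\fa$, supported in $B_1$, with integral $1$. Let $E$ be uniform. Define functions on $G/M$ by
\begin{align*}
F_0(g)&=e^{-\vf(\Gr(g^-,g^+))}\,p(g^-,g^+)\,f(g^+)\,\chi(b^+(g)),\\
F_1(g)&=e^{-\vf(\Gr(g^-,g^+))}\,q(g^-,g^+)\,f'(g^-)\,\chi(\ii b^-(g))\,\mathbf 1_E(g^+).
\end{align*}
Then $\tilde m(F_0)=\nu(f)$ and $\tilde m(F_1)=\bar\nu(f')+O(\nu(\F-E))$. The sum of the $\G$-translates of $F_1$ is tame. We compute in two ways the sum over $\g\in\G$ of
$$J_\g=\int_G\int_\C F_0(g)\,F_1(\g^{-1}ge^v)\,\theta_t(v)\,dv\,d\tilde m(g).$$

First, this sum is a correlation on $\Omega$. Since $\bar F_1$ is bounded, it is $O(\|F_0\|_1)$ uniformly in $t$, with or without the restriction $v\in\C$. So to evaluate it we may assume that $F_0$ is also tame. Lemma \ref{l:cone} then removes the restriction $v\in\C$, and (\ref{e:S}) replaces $W(v^\perp/\sqrt t)$ by $W_{\vf(v)}$ up to an error $o(1)$. Also $\bar m(W_{t+s})-\bar m(W_t)\to0$ for fixed $s$. Proposition \ref{p:mix} and dominated convergence give
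\begin{equation}\label{e:first}
\sum_\g J_\g=\frac{\tilde m(F_0)\,\tilde m(F_1)\,\bar m(W_t)}{|\bar m|^2}\int\theta+o(1).
\end{equation}

Second, use the variables $\eta=g^-$, $\xi=\g^{-1}g^+$, $b=b^+(g)$ and $b'=\ii b^-(\g^{-1}ge^v)$. Then $v=a_\g-b-b'$, where $a_\g=\sigma(\g,\xi)+\Gr(\g^{-1}\eta,\xi)$. Conformality shows that $J_\g$ equals
$$\int_E\int_\F p(\eta,\g\xi)f(\g\xi)\,q(\g^{-1}\eta,\xi)f'(\g^{-1}\eta)\,e^{-\vf(a_\g)}\big((\mathbf 1_\C\theta_t)*\chi*\chi\big)(a_\g)\,d\bar\nu(\eta)d\nu(\xi).$$
Where the integrand is nonzero, $\g=ce^vc'^{-1}$ with $c,c'$ bounded, $c^-=\eta$, $c'^+=\xi$, $v\in\C$ and $\vf(v)=t+O(1)$. So $(\eta,\g^+)$ and $(\g^-,\xi)$ stay in a compact subset of $\F^{(2)}$, and (\ref{e:contr}) applies. In particular $J_\g=O(e^{-\vf(a(\g))})$, and $J_\g=0$ unless $\vf(a(\g))=t+O(1)$.

By Lemma \ref{l:sphere} we may thus restrict to $\g$ with $\vf(a(\g))=t+O(1)$ and $a(\g)$ in a strictly smaller cone. For these, (\ref{e:contr}) also applies wherever $p(\eta,\g^+)q(\g^-,\xi)\neq0$. Hence, uniformly,
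$$J_\g=e^{-\vf(a(\g))}\Big(f(\g^+)f'(\g^-)(\theta_t*\chi*\chi)(a(\g))+O(\nu(\F-E))+o(1)\Big).$$
Sum using Lemma \ref{l:sphere} and compare with (\ref{e:first}). Then let $\nu(E)\to1$, and let $\chi$ tend to the Dirac mass at $0$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Take $W=1$, and approximate $e^s\mathbf 1_{s\leq0}$ from above and below on intervals $[-L,1]$ by continuous functions $\theta$. By Lemma \ref{l:sphere}, the range $s<-L$ contributes $O(e^{-L})$. This proves the first statement.

Let now $\vf=\Theta$. We evaluate $e^{-t}\mathcal N(t/h)$. Suppose first that $u$ is not proportional to $u_\G$, and choose $\C$ with $u_\G\notin\overline\C$. The elements with $a(\g)\in\C$ have growth rate smaller than $h$. The others contribute $o(1)$ by Lemma \ref{l:sphere}, since $\Theta(a(\g))\leq h\|a(\g)\|$. On the other hand $\kappa_t/t\to u$ in probability, by Lemma \ref{l:cone} and (\ref{e:S}), and $h\|u\|>1$. So both sides of the formula tend to $0$.

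Suppose finally that $u=u_\G/h$, so that $u$ is orthogonal to $\ker\Theta$. Put $s=\Theta(a(\g))-t$ and $z=a(\g)^\perp/\sqrt t$. The condition $h\|a(\g)\|\leq t$ reads $s+s^2/2t+h^2\|z\|^2/2\leq0$, and $e^{-t}\mathcal N(t/h)$ is the sum of $e^{-\Theta(a(\g))}e^s$ over these $\g$. Again we may restrict to $s\geq-L$, and then $z$ is bounded. By Lemma \ref{l:sphere} and uniform approximation, Proposition \ref{p:count} extends from products $\theta(s)W(z)$ to all continuous functions of $(s,z)$ with compact support. Approximating $e^s\mathbf 1_{s\leq-h^2\|z\|^2/2}$ from above and below, we obtain
$$e^{-t}\mathcal N(t/h)=\frac1{|\bar m|^2}\int_\X e^{-h^2\|S_t\|^2/2t}\,d\bar m+o(1).$$
As $t\to\infty$, the function $\exp(t-h\|tu+\sqrt t\,z\|)$ converges to $\exp(-h^2\|z\|^2/2)$ uniformly in $z\in\ker\Theta$. Since $\kappa_t=tu+S_t$, this is the second statement.
\end{proof}

\begin{thebibliography}{99}

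\bibitem{Ba} M. Babillot, On the mixing property for hyperbolic systems, \emph{Israel J. Math.} 129 (2002).

\bibitem{Be} M. E. Becker, A ratio ergodic theorem for groups of measure-preserving transformations, \emph{Illinois J. Math.} 27 (1983).

\bibitem{B1} Y. Benoist, Propri\'et\'es asymptotiques des groupes lin\'eaires, \emph{Geom. Funct. Anal.} 7 (1997).

\bibitem{B2} Y. Benoist, Propri\'et\'es asymptotiques des groupes lin\'eaires II, \emph{Adv. Stud. Pure Math.} 26 (2000).

\bibitem{CS} M. Chow and P. Sarkar, Local mixing of one-parameter diagonal flows on Anosov homogeneous spaces, \emph{Int. Math. Res. Not.} (2023).

\bibitem{ELO} S. Edwards, M. Lee and H. Oh, Anosov groups: local mixing, counting, and equidistribution, arXiv:2003.14277.

\bibitem{ELO2} S. Edwards, M. Lee and H. Oh, Local limit theorems and counting for transverse subgroups, arXiv:2611.20668.

\bibitem{EK} M. Einsiedler and A. Katok, Invariant measures on $G/\Gamma$ for split simple Lie groups, \emph{Comm. Pure Appl. Math.} 56 (2003).

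\bibitem{EM} A. Eskin and C. McMullen, Mixing, counting, and equidistribution in Lie groups, \emph{Duke Math. J.} 71 (1993).

\bibitem{FL} M. Fr\k aczyk and M. Lee, Discrete subgroups with finite Bowen-Margulis-Sullivan measure in higher rank, arXiv:2305.00610.

\bibitem{H} M. Hochman, A ratio ergodic theorem for multiparameter non-singular actions, \emph{J. Eur. Math. Soc.} 12 (2010).

\bibitem{KO} D. M. Kim and H. Oh, Relatively Anosov groups: finiteness, measure of maximal entropy, and reparameterization, arXiv:2404.09745.

\bibitem{KOP} D. M. Kim, H. Oh and W. Pan, Higher-rank local mixing for cusped positive representations, arXiv:2610.12254.

\bibitem{KOW} D. M. Kim, H. Oh and Y. Wang, Properly discontinuous actions, growth indicators, and conformal measures for transverse subgroups, arXiv:2306.06846.

\bibitem{KL} B. Kleiner and B. Leeb, Rigidity of invariant convex sets in symmetric spaces, \emph{Invent. Math.} 163 (2006).

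\bibitem{LO} M. Lee and H. Oh, Invariant measures for horospherical actions and Anosov groups, \emph{Int. Math. Res. Not.} (2023).

\bibitem{P} S. J. Patterson, The limit set of a Fuchsian group, \emph{Acta Math.} 136 (1976).

\bibitem{Q1} J.-F. Quint, Divergence exponentielle des sous-groupes discrets en rang sup\'erieur, \emph{Comment. Math. Helv.} 77 (2002).

\bibitem{Q2} J.-F. Quint, Mesures de Patterson-Sullivan en rang sup\'erieur, \emph{Geom. Funct. Anal.} 12 (2002).

\bibitem{Q3} J.-F. Quint, Propri\'et\'e de Kazhdan et sous-groupes discrets de covolume infini, \emph{Travaux math\'ematiques} XIV (2003).

\bibitem{Q4} J.-F. Quint, Groupes convexes cocompacts en rang sup\'erieur, \emph{Geom. Dedicata} 113 (2005).

\bibitem{Q5} J.-F. Quint, Groupes de Schottky et comptage, \emph{Ann. Inst. Fourier} 55 (2005).

\bibitem{R} T. Roblin, Ergodicit\'e et \'equidistribution en courbure n\'egative, \emph{M\'em. Soc. Math. Fr.} 95 (2003).

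\bibitem{S} A. Sambarino, The orbital counting problem for hyperconvex representations, arXiv:1203.0280.

\end{thebibliography}

\end{document}
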